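# Holomorphic leaves of maximal plurisubharmonic functions with bounded Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ be a plurisubharmonic function on an open set in $\mathbb C^n$, with locally bounded Laplacian and $(dd^cu)^{m+1}=0$. We prove that through every point where the Levi form has rank $m$ there passes a unique germ of complex submanifold of dimension $n-m$ on which $u$ is pluriharmonic, and that $(dd^cu)^m$ is laminar. This extends the Bedford–Kalka theorem to the critical regularity $C^{1,1}$, in all dimensions, and answers a question of Bedford. For $m=n-1$, on a bounded pseudoconvex domain, each of these leaves continues to an extremal analytic disc with almost all boundary values in the boundary of the domain.

## 1. Introduction

Let $u$ be plurisubharmonic (psh) on an open set $\Omega\subset\mathbb C^n$. A *harmonic disc* is a holomorphic map $\gamma:\mathbb D\to\Omega$ such that $u\circ\gamma$ is harmonic. A basic problem about the homogeneous complex Monge–Ampère equation is whether its solutions, the maximal psh functions, have nonconstant harmonic discs.

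### Previous results

* Bedford and Kalka [BK] constructed the Monge–Ampère foliation for $C^3$ solutions of constant rank, using the Frobenius theorem.
* In $\mathbb C^2$, Kruzhilin [Kru] treated $C^2$ solutions with a rotational symmetry. Yang and You [YY] recently treated all $C^2$ solutions in $\mathbb C^2$: the set $\{dd^cu\neq0\}$ is foliated with bi-Lipschitz charts, and $dd^cu$ is laminar. Their proof uses the continuity of the Hessian.
* Dujardin [Du] constructed solutions in $\mathbb C^2$, of class $C^{1,\alpha}$ for every $\alpha<1$, for which $\operatorname{supp}dd^cu$ contains no holomorphic disc.
* Sibony constructed $C^{1,1}$ solutions with points lying on no nonconstant harmonic disc (see [Du]). By Duval and Levenberg [DL], such points can form a set of positive volume.
* In view of such examples, Poletsky and Sigurdsson [PS] replaced discs by extremal Jensen measures and by cluster sets of sequences of discs.

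This leaves the class $C^{1,1}$, which Dujardin and Guedj [DG] expected to be critical. It is the natural regularity for the Dirichlet problem with smooth data [BT, Kry] and for geodesics of Kähler metrics. Bedford [Be] asked whether a foliation exists on a dense subset of $\operatorname{supp}dd^cu$ when $u\in C^{1,1}$; see [Du, Introduction]. As noted in [YY], laminarity was unknown even for Sibony's examples.

### New results

Fix $1\le m\le n-1$ and put $d=n-m$. Our hypothesis is

$$u\in PSH(\Omega),\qquad \Delta u\in L^\infty_{\rm loc}(\Omega),\qquad (dd^cu)^{m+1}=0. \tag{$H_m$}$$

Call $p\in\Omega$ *regular* if there are an $m$-dimensional complex affine subspace $H\ni p$, a holomorphic function $h$ near $p$ in $H$, and $a>0$ such that

$$h(p)=u(p),\qquad u(q)\ge \operatorname{Re}h(q)+a|q-p|^2\quad\text{for }q\in H\text{ near }p. \tag{1.1}$$

Under $(H_m)$, $u$ has a second order Taylor expansion almost everywhere. Let $\mathcal R$ be the set of points where this expansion exists and its Levi form has rank $m$. Every point of $\mathcal R$ is regular, and $\mathcal R$ carries the current $T=(dd^cu)^m$.

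A *box* is a set $\mathcal L=\bigcup_{a\in E}\Gamma_a\subset\Omega$ of the following kind. The set $E\subset\mathbb C^m$ is compact. After a permutation of coordinates, $\Gamma_a$ is the graph of a holomorphic map $f_a:B\to\mathbb C^m$ on a fixed ball $B\subset\mathbb C^d$. The map $(z,a)\mapsto(z,f_a(z))$ is bi-Lipschitz, and $u$ is pluriharmonic on each $\Gamma_a$.

**Theorem A.** *Assume $(H_m)$.*

1. *Through every regular point $p$ passes a $d$-dimensional complex submanifold $L_p$ on which $u$ is pluriharmonic. Every harmonic disc with centre $p$ maps a neighbourhood of $0$ into $L_p$.*
2. *The set $\mathcal R$ is covered by countably many boxes. On each of them*
$$\mathbf 1_{\mathcal L}\,T=\int_E[\Gamma_a]\,\rho(a)\,dV(a)$$
*with $\rho\ge0$ bounded. In particular $T$ is laminar.*
3. *If $u\in C^2$, the $L_p$ foliate the open set $\mathcal R$, with bi-Lipschitz charts.*

Here *laminar* has its usual meaning [DG]: locally, up to an arbitrarily small mass, $T$ is exhausted by currents $T_i\le T$ on disjoint open sets, each an integral of disjoint holomorphic graphs.

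Write $\gamma^*$ for radial limits and $\lambda$ for normalized arc length on a circle.

**Theorem B.** *Let $\Omega$ be a bounded pseudoconvex domain, assume $(H_{n-1})$, and let $p$ be regular. There is a harmonic disc $\gamma:\mathbb D\to\Omega$ with $\gamma(0)=p$ and $\gamma^*\in\partial\Omega$ almost everywhere. Every harmonic disc with centre $p$ has the form $\gamma\circ\phi$, where $\phi:\mathbb D\to\mathbb D$ is holomorphic and $\phi(0)=0$.*

Theorem A answers Bedford's question affirmatively: leaves pass through a dense subset of $\operatorname{supp}T$ of full mass. One cannot replace "dense" by "open and dense".

**Theorem C.** *There is a maximal psh function $u\in C^{1,1}$ on the unit ball of $\mathbb C^2$, with $dd^cu\ne0$, such that the points lying on embedded harmonic discs meet $\operatorname{supp}dd^cu$ in a relatively meagre set.*

We note three immediate consequences.

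* *Every maximal psh function with locally bounded Laplacian has embedded harmonic discs through a set that meets each ball of its domain in positive volume.* Apply Theorem A with $m$ the essential maximum of the rank on the ball; rank $0$ is trivial.
* Let $\Omega$ be smoothly bounded and strictly pseudoconvex, and let $u$ be the maximal function with smooth boundary values $\varphi$. Then $u\in C^{1,1}(\overline\Omega)$ by [Kry]. At each regular point (with $m=n-1$), Theorem B gives $u(p)=\int\varphi\circ\gamma^*\,d\lambda$. So *the minimum over Jensen measures in [PS, §6] is attained by a single analytic disc*.
* Chen's weak geodesic $\Phi=(\varphi_t)$ between Kähler potentials on a compact Kähler manifold $(X^N,\omega)$ has bounded complex Hessian [Ch]. Hence $(\omega+dd^c\Phi)^N$ is laminar. Moreover, at every interior time $t$, almost every point for the measure $(\omega+dd^c\varphi_t)^N$ lies on a harmonic disc transverse to $X$.

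### Method

We extend peak functions from the slice $H$ by the Ohsawa–Takegoshi theorem. Maximality gives a mean value inequality that is stronger than the usual one. It forces the extensions to stay bounded and to concentrate on sets of finite area. We then adjoin a weak limit of their averages as a new coordinate, and show that a lifted Jensen measure sweeps out an analytic curve.

Several ingredients have precedents. Extension from a strictly pseudoconvex slice is used by Şahutoğlu and Straube [SS], who also prove, by another method, a pointwise criterion for discs in smooth boundaries. The base case of Lemma 2.2 is the standard Bergman kernel bound used in [BB]. The sweeping argument in §3 is a variant of the subordination principle of [PS]. The determinant argument goes back to Bishop [Bi], and the symplectic identity in §5 to Semmes [Se] and Donaldson [Do].

## 2. A mean value inequality

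We use Hörmander's $L^2$ estimate, basic Bedford–Taylor theory, and two further results.

**(OT)** [OT] Let $\Omega\subset\mathbb C^n$ be bounded and pseudoconvex, $H$ a complex affine subspace, and $\varphi\in PSH(\Omega)$. Every $f\in\mathcal O(\Omega\cap H)$ has an extension $F\in\mathcal O(\Omega)$ with $\int_\Omega|F|^2e^{-\varphi}\le C\int_{\Omega\cap H}|f|^2e^{-\varphi}$. The constant depends only on $n$ and $\operatorname{diam}\Omega$.

**(W)** (Wermer's theorem on maximum modulus algebras [AW, Ch. 11].) Let $D$ be a disc and let $X\subset D\times\mathbb C^N$ be nonempty, bounded and relatively closed. Suppose that $|P(y)|\le\max_{X\cap(\partial\Delta\times\mathbb C^N)}|P|$ for every disc $\Delta\Subset D$, every $y\in X$ over $\Delta$, and every polynomial $P$. If the fibres of $X$ over $D$ have bounded cardinality, then $X$ is an analytic set of pure dimension one.

Let $\mathcal S_m(A)$ be the class of continuous psh functions $u$ such that $A|q|^2-u$ is psh and $(dd^cu)^{m+1}=0$. A function satisfying $(H_m)$ lies in some $\mathcal S_m(A)$ on each relatively compact open set. By elliptic regularity it lies in $W^{2,\kappa}_{\rm loc}$ for all $\kappa<\infty$. So it is $C^1$, and its gradient is differentiable almost everywhere. Mollification shows that the powers of $dd^cu$ can be computed pointwise almost everywhere. If $n>m$, then $u$ is maximal, so $v-ku$ satisfies the maximum principle for every psh $v$ and every $k>0$.

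**Lemma 2.1.** *If $u\in\mathcal S_m(A)$ and $g$ is a holomorphic map with $\|g'\|\le1$, then $u\circ g\in\mathcal S_m(A)$.*

*Proof.* Only the equation needs proof, and we may work locally. The mollifications $u_\delta$ satisfy $(dd^cu_\delta)^{m+1}\to0$ in $L^1_{\rm loc}$. By Fubini's theorem, along a subsequence the same holds for $u_\delta\circ(g+b)$, for almost every small vector $b$. The Monge–Ampère operator is continuous under locally uniform convergence. Let $\delta\to0$ and then $b\to0$. ∎

**Lemma 2.2.** *Let $n\ge m$. Let $u\in\mathcal S_m(A)$ and $v$ be psh on $B(p,r)\subset\mathbb C^n$. For real $k\ge r^{-2}$,*
$$e^{v(p)-ku(p)}\le C(n,A)\,k^m\,r^{2m-2n}\int_{B(p,r)}e^{v-ku}\,dV .$$

*Proof.* Replacing $u$ by $r^{-2}u(p+r\,\cdot)$ and $k$ by $kr^2$, assume $p=0$ and $r=1$. Put $\Phi=e^{v-ku}$. The function $\Phi e^{kA|q|^2}$ is psh. Averaging it over $B(0,k^{-1/2})$ gives $\Phi(0)\le Ck^n\int\Phi$. This proves the lemma if $n=m$ or $k\le16$.

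Let $n>m$ and $k\ge16$, and use induction on $n$. We only use values in $B(0,3/4)$, so by decreasing approximation we may take $v$ continuous. Let $t_0=1/(4\sqrt n)$, and let $P_t$ be the closed polydisc of radius $t\in[t_0,2t_0]$ about $0$. For $|\xi|=t$ put
$$\phi_j(\xi)=\max\{\Phi(q):q\in P_t,\ q_j=\xi\}.$$
Let $h_j$ be the harmonic extension of $\phi_j$ to the disc, and put $h(q)=\sum_jh_j(q_j)$.

The function $h$ is positive and pluriharmonic, so $-\log h$ is psh. Also $v-\log h-ku\le0$ on $\partial P_t$. By maximality,
$$\Phi(0)\le h(0)=\sum_j\int_{|\xi|=t}\phi_j\,d\lambda .$$
Lemma 2.1 and the induction hypothesis, applied to balls of radius $1/4$ in the hyperplane $\{q_j=\xi\}$, give
$$\phi_j(\xi)\le Ck^m\int_{B(0,3/4)\cap\{q_j=\xi\}}\Phi .$$
Insert this and integrate over $t\in[t_0,2t_0]$. ∎

## 3. Construction of an analytic curve

In this section $m=n-1$, $u\in\mathcal S_m(A)$ on $\Omega$, and $G\Subset\Omega$ is open. Suppose $s_k\in\mathcal O(\Omega)$, $k=1,2,\dots$, satisfy

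$$\sup_k\ k^m\int_\Omega|s_k|^2e^{-2ku}\,dV<\infty. \tag{3.1}$$

By Lemma 2.2 there is $R$ with $|s_k|e^{-ku}\le R$ on $\overline G$ for all $k$. Put

$$\Sigma=\{(q,\zeta)\in\overline G\times\mathbb C:|\zeta|=e^{-u(q)}\},\qquad F_N(q,\zeta)=\frac1N\sum_{k=N}^{2N-1}s_k(q)\zeta^k. \tag{3.2}$$

Then $|F_N|\le R$ on $\Sigma$.

**Proposition 3.1.** *Let $x_0\in\Sigma$ lie over $G$, and let $t_0\neq0$ be a cluster value of $(F_N(x_0))$. There are finite convex combinations $c_j$ of the $F_N$ with $N\ge j$, and a closed analytic subset $V\subset G\times\mathbb C\times\mathbb C^*$ of pure dimension one, such that*
$$(x_0,t_0)\in V\subset\overline{\mathcal E},\qquad\text{where }\ \mathcal E=\{(x,t)\in\Sigma\times\mathbb C: c_j(x)\to t\}.$$

Note that $u=-\log|\zeta|$ on $V$, so $u$ is harmonic along $V$.

*Proof.* For a compact set $K$, let $\mathcal P(K)$ be the cone of functions continuous and psh near $K$.

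**Step 1: a Jensen measure.** Let $b\Sigma$ be the part of $\Sigma$ over $\partial G$. We claim that $\max_\Sigma\psi=\max_{b\Sigma}\psi$ for $\psi\in\mathcal P(\Sigma)$.

If not, after smoothing and a small perturbation, a smooth strictly psh $\psi$ has its maximum on $\Sigma$ at a point $x_1$ over $G$. Its Levi polynomial $P$ at $x_1$ satisfies $P(x_1)=0$ and, for some $\eta>0$,
$$\operatorname{Re}P(x)\le-\eta|x-x_1|^2\qquad\text{for }x\in\Sigma\text{ near }x_1 .$$
Near $x_1$, $\Sigma$ is a $C^1$ hypersurface.

If $dP(x_1)=0$, the real part of a holomorphic quadratic form is negative definite on $T_{x_1}\Sigma$. This is impossible, since $T_{x_1}\Sigma$ contains a complex line.

If $dP(x_1)\ne0$, then $d\operatorname{Re}P$ is a nonzero multiple of $d(\log|\zeta|+u)$ at $x_1$. So $\{P=0\}$ is locally a graph $\zeta=g(q)$, and it meets $\Sigma$ only at $x_1$. Then $u+\log|g|$ has an isolated zero, which must be a strict local maximum or minimum. The first contradicts subharmonicity and the second contradicts maximality. This proves the claim.

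By the Hahn–Banach theorem there is a probability measure $\sigma$ on $b\Sigma$ with $\psi(x_0)\le\sigma(\psi)$ for all $\psi\in\mathcal P(\Sigma)$.

Choose a subsequence along which $F_N(x_0)\to t_0$ and $F_N$ converges weakly in $L^2(\sigma)$ to some $c$. Mazur's lemma gives convex combinations $c_j$ of the $F_N$, $N\ge j$, with
$$c_j(x_0)\to t_0,\qquad\|c_j-c\|_{L^2(\sigma)}\le2^{-j}.$$
This defines the Borel set $\mathcal E$. Put $K=\Sigma\times\{|t|\le R\}$ and $y_0=(x_0,t_0)$. Let $\nu$ be the image of $\sigma$ under $x\mapsto(x,c(x))$. Applying the Jensen inequality to $\psi(x,c_j(x))$ and letting $j\to\infty$ gives

$$\psi(y_0)\le\nu(\psi)\qquad(\psi\in\mathcal P(K)). \tag{3.3}$$

**Step 2: $\mathcal E$ is thin.** *For each $\varepsilon>0$, the set $\mathcal E\cap\{|t|\ge\varepsilon\}$ projects into a compact set $Z_\varepsilon\subset\overline G$ of finite Hausdorff measure $\mathcal H^2$, with at most $R^2/\varepsilon^2$ points over each point.*

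Write $c_j=\sum_{k\ge j}\alpha_{jk}s_k\zeta^k$, where $\alpha_{jk}\ge0$ and $\sum_k\alpha_{jk}=1$. By (3.1), the measures
$$\tau_j=\sum_k\alpha_{jk}k^m|s_k|^2e^{-2ku}\,dV$$
have bounded mass. Let $\tau$ be a weak limit of a subsequence. Let $(q,\zeta)\in\Sigma$, $0<r<\operatorname{dist}(G,\partial\Omega)$ and $j\ge r^{-2}$. By Cauchy–Schwarz and Lemma 2.2,
$$|c_j(q,\zeta)|^2\le\sum_k\alpha_{jk}|s_k(q)|^2e^{-2ku(q)}\le Cr^{-2}\tau_j(B(q,r)).$$
So $\mathcal E\cap\{|t|\ge\varepsilon\}$ projects into the set $Z_\varepsilon$ of points $q\in\overline G$ with $\tau(\overline B(q,r))\ge\varepsilon^2r^2/C$ for all such $r$. This set is closed. Its $3r$-separated subsets have $O(r^{-2})$ points, so $\mathcal H^2(Z_\varepsilon)<\infty$.

Now fix $q$, and let $(q,e^{-u(q)}\omega_i,t_i)$ be finitely many distinct points of $\mathcal E$. The $\omega_i$ are distinct and unimodular. For unimodular $\omega\ne1$ we have
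$$\Big|\sum_k\alpha_{jk}\omega^k\Big|\le\frac{2}{j|1-\omega|}.$$
Thus, in $\ell^2$ with weights $(\alpha_{jk})_k$, the Gram matrix of the vectors $(\overline\omega_i^{\,k})_k$ tends to the identity as $j\to\infty$. The vector $(s_k(q)e^{-ku(q)})_k$ has norm at most $R$, and its inner products with these vectors tend to the $t_i$. Hence $\sum|t_i|^2\le R^2$.

**Step 3: sweeping.** Let $\mathcal M$ be the set of probability measures $\mu$ on $K$ for which there is a constant $C_\mu$ with
$$\mu(\psi)\le C_\mu\,\nu(\psi)\qquad\text{for all }\psi\in\mathcal P(K)\text{ with }\psi\ge0\text{ on }K.$$
Normalized restrictions of measures in $\mathcal M$ belong to $\mathcal M$. Taking $\psi=|t-c_j(x)|^2$ and summing over $j$ shows that every $\mu\in\mathcal M$ is carried by $\mathcal E$. Let $Y$ be the closure of the union of the supports of the measures in $\mathcal M$. By (3.3), $y_0\in Y\subset\overline{\mathcal E}$.

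*Claim. Let $U\subset G\times\mathbb C^2$ be open, and let $\mu\in\mathcal M$ satisfy $\mu(U)=1$. There is $\mu'\in\mathcal M$, supported in $\partial U$, with $\mu(\psi)\le\mu'(\psi)$ for all $\psi\in\mathcal P(K\cap\overline U)$.*

Consider the convex cone of functions on $K\cap\partial U$ of the form
$$\psi_1-\mu(\psi_1)-\psi_2+C_\mu\nu(\psi_2),\qquad\psi_1\in\mathcal P(K\cap\overline U),\quad 0\le\psi_2\in\mathcal P(K).$$
We need a probability measure that is nonnegative on this cone. By Hahn–Banach, it suffices to show that no element of the cone is less than a constant $-\eta<0$ everywhere on $K\cap\partial U$.

If one were, define
$$\psi=\max\{\psi_2,\ \psi_1-\mu(\psi_1)+C_\mu\nu(\psi_2)+\eta\}\ \text{ in }U,\qquad\psi=\psi_2\ \text{ outside }U .$$
This is a nonnegative element of $\mathcal P(K)$. Since $\nu(U)=0$, we get $\mu(\psi)\ge C_\mu\nu(\psi)+\eta$. This contradiction proves the claim.

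Let $y\in Y\cap U$. By restriction there are $\mu_i\in\mathcal M$ supported in $B(y,1/i)$. For large $i$ let $\mu_i'$ be given by the claim, and let $\mu_y$ be a weak limit of a subsequence of the $\mu_i'$. Then

$$\operatorname{supp}\mu_y\subset Y\cap\partial U,\qquad \mu_y(P)=P(y)\quad\text{for all polynomials }P. \tag{3.4}$$

We shall show that $V=Y\cap(G\times\mathbb C\times\mathbb C^*)$ is an analytic curve. Fix $y_*=(q_*,\zeta_*,t_*)\in V$ and $0<\varepsilon<|t_*|/2$.

**Step 4: a good projection.** Choose a small $\rho$ with $\mathcal H^2(Z_\varepsilon\cap\partial B(q_*,\rho))=0$. A ball of radius $\delta$ centred on this sphere meets a proportion $O(\delta^2)$ of the complex hyperplanes through $q_*$. So almost every such hyperplane misses $Z_\varepsilon\cap\partial B(q_*,\rho)$.

We may therefore choose unitary coordinates $(z,w)\in\mathbb C\times\mathbb C^m$, centred at $q_*$, such that for all small $r$
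$$Z_\varepsilon\cap\{|z|\le r,\ |w|=\rho\}=\emptyset .$$
By Eilenberg's inequality, the number of points of $Z_\varepsilon$ over $z$ is an integrable function on $\mathbb C$. Fix a small $r$ for which it is integrable on the circle $|z|=r$. Put
$$U=\{|z|<r,\ |w|<\rho\}\times\mathbb C^2,\qquad\Gamma=\mathcal E\cap\{|z|=r,\ |t|>\varepsilon\}.$$
By Step 2, the cardinality $M(z)$ of the fibre $\Gamma_z$ is integrable on the circle. Thus $\Lambda(S)=\int\#(S\cap\Gamma_z)\,d\lambda(z)$ is a finite measure carried by $\Gamma$.

Let $y\in Y\cap U$, with $\mu_i,\mu_i',\mu_y$ as in Step 3. Let $h(z)$ be a harmonic polynomial that is positive on $|z|\le r$. By Harnack's inequality, for large $i$,
$$\mu_i'(h)=\mu_i(h)\le C_y\int h\,d\lambda .$$
So the $z$-marginal of $\mu_i'$, restricted to the circle, is at most $C_y\lambda$. The part of $\mu_i'$ in $\{|t|>\varepsilon\}$ is carried by $\Gamma$, and is therefore at most $C_y\Lambda$. On the open set $\{|t|>\varepsilon\}$ this bound passes to the weak limit. Hence $\mu_y$ is carried by $\Gamma\cup\{|t|\le\varepsilon\}$.

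Modify $\mu_y$ by sweeping its part over $|z|<r$ to the circle with the Poisson kernel in $z$, keeping the other coordinates fixed. The resulting measure $\tilde\mu_y$ is compactly supported and lies over $|z|=r$. It still represents $y$ on polynomials, and it is still carried by $\Gamma\cup\{|t|\le\varepsilon\}$.

**Step 5: finite fibres.** Let $y\in Y\cap U$ lie over $z_0$. The $z$-marginal of $\tilde\mu_y$ is the harmonic measure $\omega_{z_0}$. Disintegrate $\tilde\mu_y=\int\mu_{y,z}\,d\omega_{z_0}(z)$, and for a polynomial $P$ put $P^y(z)=\mu_{y,z}(P)$.

Let $\beta$ be a Möbius map of $\{|z|<r\}$ onto $\mathbb D$ with $\beta(z_0)=0$. Then $\int\beta^lP^y\,d\omega_{z_0}$ equals $0$ for $l\ge1$, and equals $P(y)$ for $l=0$. So $P^y$ is the boundary function of a bounded holomorphic function whose value at $z_0$ is $P(y)$.

Let $y_1,\dots,y_L$ be distinct points of $Y\cap U\cap\{|t|>2\varepsilon\}$ over $z_0$. Choose polynomials with $P_j(y_i)=\delta_{ij}$. For an integer $b\ge1$, the function
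$$D_b(z)=\det\big((t^bP_j)^{y_i}(z)\big)_{i,j\le L}$$
is bounded and holomorphic, and $D_b(z_0)=\prod_it(y_i)^b$. Almost everywhere on the circle, multilinearity gives
$$D_b(z)=\int\prod_it(y_i')^b\,\det\big(P_j(y_i')\big)\ d\mu_{y_1,z}(y_1')\cdots d\mu_{y_L,z}(y_L').$$
The integrand vanishes unless the $y_i'$ are distinct. In that case at most $M(z)$ of them have $|t|>\varepsilon$. Therefore
$$|D_b(z)|\le C\big(\varepsilon^L(R/\varepsilon)^{M(z)}\big)^b,$$
with $C$ independent of $b$. Apply $\log|D_b(z_0)|\le\int\log|D_b|\,d\omega_{z_0}$, divide by $b$, and let $b\to\infty$. This gives
$$L\log2\le\log(R/\varepsilon)\int M\,d\omega_{z_0}.$$
So the fibres of $Y\cap U\cap\{|t|>2\varepsilon\}$ over $|z|\le r/2$ have bounded cardinality.

In particular $y_*$ is isolated in its fibre. Choose a small ball $B'$ about $y_*$ in the variables $(w,\zeta,t)$, and then a small disc $D'$ about $z=0$, with $Y\cap(\overline{D'}\times\partial B')=\emptyset$. Apply (3.4) to the open sets $\Delta\times B'$ with $\Delta\Subset D'$. It shows that $Y\cap(D'\times B')$ satisfies the hypotheses of (W). Hence $V$ is analytic of pure dimension one near $y_*$. ∎

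## 4. The local leaf

Write $q=(z,w)\in\mathbb C^d\times\mathbb C^m$ and $Q_r=\{|z|<r,\ |w|<r\}$. In this section we assume

$$u\in\mathcal S_m(A)\text{ on }Q_4,\qquad u(0)=0,\qquad u(0,w)\ge|w|^2. \tag{N}$$

Any regular point can be put in this form. Choose unitary coordinates centred at $p$ with $H=\{z=0\}$, subtract $\operatorname{Re}h(w)$, dilate, and multiply by a constant. Unless indicated otherwise, constants in this section depend only on $n$ and $A$.

**Lemma 4.1.** *Let $\ell\subset\mathbb C^d$ be a complex line through $0$. For real $k\ge1$ there are holomorphic maps $s_k:Q_4\to\mathbb C$ and $\tilde s_k:Q_4\to\mathbb C^m$ with $s_k(0,w)=1$, $\tilde s_k(0,w)=\sqrt k\,w$, and*

$$\int_{Q_4\cap(\ell\times\mathbb C^m)}\frac{|s_k|^2+|\tilde s_k|^2}{|z|}\,e^{-2ku}\le Ck^{-m},\qquad(|s_k|+|\tilde s_k|)\,e^{-ku}\le R\ \text{ on }Q_3. \tag{4.1}$$

*Proof.* By (N), $\int(1+k|w|^2)e^{-2ku(0,w)}\,dV(w)\le Ck^{-m}$. Identify $\ell$ with $\mathbb C$. Extend $1$ and $\sqrt k\,w$ from $\{\xi=0\}$ to $\{|\xi|<2,\ |w|<4\}$ by (OT), with weight $2ku(\xi^2,w)$. The even parts of these extensions are functions of $(z,w)$, where $z=\xi^2$. The change of variables gives the first estimate.

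Extend these functions to $Q_4$ by (OT) again. Their weighted square integrals are $O(k^{-m})$, so Lemma 2.2 gives the second estimate. ∎

**Lemma 4.2.** *Let $\gamma_0=(\alpha,g_0)$ and $\gamma_1=(\alpha,g_1)$ be harmonic discs in $\{|z|<1,\ |w|<1/2\}$ with the same first component. Suppose $\gamma_0(0)=0$, and put $b=g_1(0)$. Then*
$$|g_1(\xi)-g_0(\xi)-b|\le C|\xi|\,|b|\qquad\text{for }|\xi|\le1/C .$$
*In particular, two germs of harmonic discs with centre $0$ and the same first component are equal.*

*Proof.* For a holomorphic disc $\gamma$ with relatively compact image in $Q_4$, put $I(\gamma)=\int u\circ\gamma^*\,d\lambda$. For $v\in\mathbb C^m$ with $|v|<3$, let $\Theta(v)=I(\gamma_0+(0,v))$.

Both $\Theta$ and $A|v|^2-\Theta$ are psh. Also $\Theta(0)=0$ and $\Theta(v)\ge u(0,v)\ge0$. So for $|v|\le1$ the mean of $\Theta$ on $B(0,2|v|)$ is at most $4A|v|^2$. The sub-mean inequality on $B(v,|v|)$ now gives
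$$\Theta(v)\le C_1|v|^2\quad(|v|\le1),\qquad I(\gamma_1)=u(0,b)\le C_1|b|^2. \tag{4.2}$$

Let $\gamma$ be any disc in $Q_2$ with $\gamma(0)=(0,v)$ and $kI(\gamma)\le C_1$. Let $\operatorname{Re}\chi$, with $\chi$ holomorphic, be the least harmonic majorant of $u\circ\gamma$. The holomorphic maps $(s_k\circ\gamma)e^{-k\chi}$ and $(\tilde s_k\circ\gamma)e^{-k\chi}$ are bounded by $R$. The first has modulus at least $e^{-C_1}$ at $0$. By the Schwarz lemma, for $|\xi|\le1/C$ we have $s_k(\gamma(\xi))\ne0$ and
$$\big|(\tilde s_k/s_k)(\gamma(\xi))-\sqrt k\,v\big|\le C|\xi|. \tag{4.3}$$

Fix such a $\xi$ and put $v=g_1(\xi)-g_0(\xi)$. If $v=b=0$ there is nothing to prove. Otherwise let $k=\max(|v|,|b|)^{-2}\ge1$. By (4.2), estimate (4.3) applies to both $\gamma_1$ and $\gamma_0+(0,v)$. These discs take the same value at $\xi$. Hence
$$|v-b|\le2C|\xi|\max(|v|,|b|)\le2C|\xi|\,(|b|+|v-b|).$$
This gives the estimate after enlarging $C$. For germs, rescale the parameter and use $b=0$. ∎

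**Lemma 4.3.** *Let $d=1$. There are a constant $r_0\in(0,1)$ and a holomorphic map $f$ on $\{|z|<r_0\}$ such that $f(0)=0$, $|f|\le1/4$, and $u(z,f(z))$ is harmonic.*

*Moreover, define $\Sigma$ and $F_N$ by (3.2), with $G=Q_1$ and any family as in Lemma 4.1. If $(z,w,\zeta)\in\Sigma$, $|z|<r_0$ and $\limsup_N|F_N(z,w,\zeta)|>1/2$, then $w=f(z)$.*

*Proof.* Suppose that $g\in\mathcal O(Q_3)$ vanishes on $\{z=0\}$ and satisfies $\int_{Q_3}|g|^2|z|^{-1}e^{-2ku}\le Ck^{-m}$. Then $\log(|g|^2/|z|)$ is psh or identically $-\infty$. By Lemma 2.2, $|g|e^{-ku}\le C|z|^{1/2}$ on $Q_2$.

By (4.1), this applies to the components of $ws_k-k^{-1/2}\tilde s_k$. For $k\ge l$ it also applies to $s_ks_l-s_{k+l}$, with $k+l$ in place of $k$; here we use the integral bound for $s_k$ and the uniform bound for $s_l$. So on $Q_2$,
$$|w|\,|s_k|e^{-ku}\le C|z|^{1/2}+Rk^{-1/2},\qquad|s_ks_l-s_{k+l}|\,e^{-(k+l)u}\le C|z|^{1/2}.$$
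Shifting the range of summation in $F_{N'}$ by $l$ changes it by at most $2lR/N'$ on $\Sigma$. Therefore, on $\Sigma$,
$$|w|\,|F_N|\le C|z|^{1/2}+RN^{-1/2},\qquad|F_NF_{N'}-F_{N'}|\le C|z|^{1/2}+4RN/N' .$$

Let $x_0\in\Sigma$ lie over $Q_1$, and let $t_0$ be a cluster value of $F_N(x_0)$ with $|t_0|>1/2$. One such choice is $x_0=(0,0,1)$, $t_0=1$. Let $c_j$ and $V$ be given by Proposition 3.1. Take convex combinations in the last two inequalities. In the second, which then involves $c_jc_{j'}-c_{j'}$, let $j'\to\infty$ before $j\to\infty$. We obtain on $\mathcal E$, and hence on $V$,
$$|w|\,|t|\le C|z|^{1/2},\qquad|t|\,|t-1|\le C|z|^{1/2}. \tag{4.4}$$

Choose $r_0$ with $Cr_0^{1/2}\le1/8$, and suppose that $x_0$ lies over $|z|<r_0$. By (4.4), $|t|\ne1/2$ on $V\cap\{|z|<r_0\}$. On
$$V^+=V\cap\{|z|<r_0,\ |t|>1/2\}$$
we have $|w|\le1/4$. Hence $V^+$ is proper over the disc $\{|z|<r_0\}$. By Remmert's theorem, its projection $Z$ to the $(z,w)$-space is an analytic curve, and $Z$ is a finite branched cover of this disc. By (4.4), the only point of $Z$ over $z=0$ is the origin.

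The branches of $Z$ at the origin are images of germs of harmonic discs $(\xi^e,g_i(\xi))$. Replacing $\xi$ by powers of $\xi$, we may use the same $e$ for all branches. Lemma 4.2 gives $g_i(\xi)=g_j(\omega\xi)$ for all $i,j$ and all $\omega$ with $\omega^e=1$. So the cover has degree one, and $Z$ is the graph of a holomorphic map $f$ with the stated properties.

By Lemma 4.2, $f$ does not depend on $x_0$ or on the other choices. Since $x_0$ projects into $Z$, the last assertion follows. ∎

**Proposition 4.4.** *For any $d$, there are a constant $r>0$ and a holomorphic map $f$ on $\{|z|<r\}$ such that $f(0)=0$, $|f|\le1/4$, and $u(z,f(z))$ is pluriharmonic.*

*Proof.* Call a holomorphic map $\alpha:\{|\xi|<4\}\to\mathbb C^d$ *admissible* if $\alpha(0)=0$ and $|\alpha'|\le1$. By Lemma 2.1, $u(\alpha(\xi),w)$ then satisfies (N). Lemma 4.3 gives $f_\alpha$ on $\{|\xi|<r_0\}$ such that $u(\alpha,f_\alpha)$ is harmonic. Using the linear isometries $\alpha$, define $f$ on $\{|z|<r_0\}$ line by line. This is consistent by Lemma 4.2.

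Put $r_1=r_0/(8R)$. We claim that
$$f_\alpha(\xi)=f(\alpha(\xi))\qquad\text{for every admissible }\alpha\text{ and }|\xi|<r_1. \tag{4.5}$$
Fix $\xi$, choose a line $\ell$ through $0$ containing $\alpha(\xi)$, and form $F_N$ from the functions of Lemma 4.1 for this line. Since $u(\alpha,f_\alpha)$ is harmonic, there is a holomorphic function $\zeta$ with $\zeta(0)=1$ and $|\zeta|=e^{-u(\alpha,f_\alpha)}$.

The holomorphic function $F_N(\alpha,f_\alpha,\zeta)$ is bounded by $R$ and equals $1$ at $0$. By the Schwarz lemma its modulus at $\xi$ is at least $3/4$. The last assertion of Lemma 4.3, applied in $\ell\times\mathbb C^m$, gives (4.5).

Let $\xi^0=(r_1/2,\dots,r_1/2)\in\mathbb C^d$ and
$$\Xi(\xi)=\eta\,\xi_1\cdots\xi_d\,(\xi-\xi^0).$$
If the constant $\eta>0$ is small, $\Xi$ is admissible in each variable when the others are fixed with modulus less than $r_1$. By (4.5) and Hartogs' theorem, $f\circ\Xi$ is holomorphic on the polydisc of radius $r_1$. We have $\Xi(\xi^0)=0$, and $\Xi'(\xi^0)$ is invertible. So $f$ is holomorphic on a ball about $0$ whose radius depends only on $n$ and $A$.

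Finally, $u(z,f(z))$ is psh and is harmonic on every line through $0$. Its spherical means about $0$ are therefore constant. So it is harmonic, and hence pluriharmonic. ∎

**Proof of Theorem A(1).** Let $L_p$ be the graph of $f$. If $(\alpha,g)$ is a germ of harmonic disc with centre $0$, so is $(\alpha,f\circ\alpha)$. By Lemma 4.2, $g=f\circ\alpha$. ∎

## 5. Laminarity: proof of Theorem A(2) and A(3)

**Boxes.** Choose $m$ of the coordinates to be $w$. Let $\mathcal R_j$ be the set of points $p$ such that, for some pluriharmonic $h$, the function $j^3(u(p+q/j)-h(q))$ satisfies (N) with $A=j^2$. A positive semidefinite matrix of rank $m$ has a positive definite principal $m\times m$ submatrix. So these sets, for all $j$ and all choices of $w$, cover $\mathcal R$.

By Proposition 4.4, the leaves through points $p\in\mathcal R_j$ are graphs $w=f_p(z)$ of uniform size. Let $\delta>0$ be small in terms of $j$. Consider the points of $\mathcal R_j$ in a ball of radius $\delta$ about a point $(z_*,w_*)$, and put $B=B(z_*,\delta)$. For two such points $p,p'$, apply Lemma 4.2 in the normalized coordinates at $p$, with $\alpha$ linear. It gives
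$$|f_p(z)-f_{p'}(z)|\le3\,|f_p(z')-f_{p'}(z')|\qquad(z,z'\in B).$$
The $f_p$ are uniformly bounded on a larger ball. Take the closure of this family, and index it by $a=f(z_*)$. The result is a box. Countably many such boxes cover $\mathcal R$.

If $u\in C^2$, every point of $\mathcal R$ has a neighbourhood contained in a single $\mathcal R_j$. The box centred there contains a neighbourhood of the point, and $E$ contains a neighbourhood of $w_*$. With the uniqueness in A(1), this proves A(3).

**The gradient is holomorphic along leaves.** Let $\gamma$ be a harmonic disc and $X:\mathbb C\to\mathbb C^n$ a polynomial map. For $\varepsilon>0$, the functions $\varepsilon^{-1}(u(\gamma+\varepsilon X)-u(\gamma))$ are subharmonic. As $\varepsilon\to0$ they converge locally uniformly to $2\operatorname{Re}\sum_j u_{q_j}(\gamma)X_j$. Using $\pm X$ and $\pm iX$, we see that $\sum_j u_{q_j}(\gamma)X_j$ is harmonic. So $u_{q_j}(\gamma(\xi))$ and $\xi\,u_{q_j}(\gamma(\xi))$ are both harmonic, which forces $u_{q_j}\circ\gamma$ to be holomorphic. In particular,
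$$P_a(z)=u_w(z,f_a(z))\in\mathbb C^m$$
is holomorphic in $z$.

**The transverse measure.** Put $\Psi(z,a)=(z,f_a(z))$. By Morrey's inequality and the maximal function theorem, there is an integrable function $M$ with
$$|\nabla u(q)-\nabla u(q')|\le M(q)\,|q-q'|\qquad(q,q'\in\mathcal L).$$
Since $\Psi$ is bi-Lipschitz, almost every $a\in E$ has the following properties.

* It is a density point of $E$.
* For every $z\in B$, the map $b\mapsto f_b(z)$ is differentiable at $a$ relative to $E$. Its real-linear derivative $J(z)$ is invertible, and $J(z)X$ is holomorphic in $z$ for each $X\in\mathbb C^m$. (Use Rademacher's theorem for a countable dense set of $z$, and then Montel's theorem.)
* The function $M\circ\Psi(\cdot,a)$ is integrable, and $\nabla u$ is differentiable at $\Psi(z,a)$ for almost every $z$.

Fix such an $a$ and a vector $X\in\mathbb C^m$. Choose $b_i\in E$ and $\varepsilon_i\downarrow0$ with $(b_i-a)/\varepsilon_i\to X$. By dominated convergence, $(P_{b_i}-P_a)/\varepsilon_i$ tends in $L^1(B)$ to
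$$QX:=u_{ww}\,JX+u_{w\bar w}\,\overline{JX}.$$
So $QX$ agrees almost everywhere with a holomorphic map. The matrix $u_{ww}$ is symmetric. With the complex bilinear dot product, we therefore have
$$QX\cdot JX'-QX'\cdot JX=2i\operatorname{Im}\sum_{j,k}u_{w_j\bar w_k}\,(JX')_j\,\overline{(JX)_k}.$$
The left side is holomorphic in $z$ and the right side is purely imaginary. Both are therefore constant. Thus $J(z)^*dd^c_wu$ is independent of $z$ outside a null set.

The Levi form is positive semidefinite and vanishes on the tangent space of $\Gamma_a$. So this tangent space lies in its kernel. Consequently, almost everywhere on $B\times E$, the pointwise pull-back $\Psi^*dd^cu$ involves only the differentials of $a$, with coefficients independent of $z$. Hence $\Psi^*T=\rho(a)\,dV(a)$ with $\rho$ bounded.

Since $J(z_*)$ is the identity and $J$ is continuous and invertible, $\det J>0$. So $\Psi$ preserves orientation and $\rho\ge0$. For a test form $\varphi$ of bidegree $(d,d)$, the area formula gives
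$$\int_{\mathcal L}T\wedge\varphi=\int_E\Big(\int_{\Gamma_a}\varphi\Big)\rho(a)\,dV(a).$$

Finally, let $\|T\|$ be the trace measure. For $\|T\|$-almost every point there is a box that carries a proportion at least $1-\varepsilon$ of the mass of every small ball about that point. The Vitali–Besicovitch covering theorem gives disjoint balls of this kind that cover almost all the mass. On each ball, the corresponding current $\mathbf 1_{\mathcal L}T\le T$ is an integral of disjoint graphs. Hence $T$ is laminar. ∎

## 6. Extremal discs: proof of Theorem B

**Global peak functions.** Let $H$ and $h$ be as in (1.1). Let $\chi$ be a cutoff function on $H$, equal to $1$ near $p$ and supported where (1.1) holds. Apply Hörmander's estimate on $\Omega\cap H$ with weight $2ku+2m\log|q-p|$. It gives $v_k$ with $\bar\partial v_k=e^{kh}\bar\partial\chi$ and, for some $\delta>0$,
$$\int_{\Omega\cap H}|v_k|^2|q-p|^{-2m}e^{-2ku}\le Ce^{-\delta k}.$$
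In particular $v_k(p)=0$. The holomorphic function $\chi e^{kh}-v_k$ has square integral $O(k^{-m})$ with respect to $e^{-2ku}dV$. By (OT) it extends to $s_k\in\mathcal O(\Omega)$ satisfying (3.1), with $s_k(p)=e^{ku(p)}$. So $F_N(x_0)=1$ at $x_0=(p,e^{-u(p)})$.

**Discs in subdomains.** Let $G\Subset\Omega$ be an open set containing $p$. Proposition 3.1, applied on a relatively compact neighbourhood of $\overline G$, gives a bounded curve $V$ through $(x_0,1)$ that is closed in $G\times\mathbb C\times\mathbb C^*$. Uniformize the normalization of a component through this point. This gives a map
$$(\gamma_G,\zeta,t):\mathbb D\to V,\qquad\gamma_G(0)=p,$$
and $\gamma_G$ is a harmonic disc.

No radial limit of this map lies in $G\times\mathbb C\times\mathbb C^*$. Otherwise the image of the radius would converge in the normalization, and its lift would converge in $\mathbb D$. Since $t$ is bounded and not identically zero, $t^*\neq0$ almost everywhere. Hence $\gamma_G^*\in\partial G$ almost everywhere.

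**The universal disc.** Consider all irreducible germs of analytic curves, at points of $\Omega$, on whose normalization $u$ is harmonic. With the normalizations as charts, they form a one-dimensional complex manifold, which is Hausdorff by the identity theorem. Let $L$ be the component containing the germ of $L_p$ at $p$.

The natural map $L\to\Omega$ is bounded and nonconstant, so $L$ is covered by $\mathbb D$. Composition gives a harmonic disc $\gamma$, normalized so that $0$ corresponds to the germ of $L_p$ at $p$. By Theorem A(1), every nonconstant harmonic disc with centre $p$ lifts to $L$, and then to $\mathbb D$. This proves the factorization statement. In particular $\gamma_G=\gamma\circ\phi_G$ with $\phi_G(0)=0$.

**Boundary values.** Let $r_j\uparrow1$, and exhaust $\Omega$ by open sets $G_j\Subset\Omega$ containing $\gamma(r_j\overline{\mathbb D})$. Since $\gamma_{G_j}^*\in\partial G_j$, we have $|\phi_{G_j}^*|>r_j$ almost everywhere. For a continuous psh function $\psi$ on $\mathbb C^n$,
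$$\int\psi(\gamma(r_j\xi))\,d\lambda(\xi)\le\int\psi\circ\gamma_{G_j}^*\,d\lambda\le\int\psi\circ\gamma^*\,d\lambda .$$
The second inequality is Littlewood's subordination principle. For the first, take the Poisson modification of $\psi\circ\gamma$ on $r_j\mathbb D$, compose it with $\phi_{G_j}$, and use the sub-mean inequality.

The left side tends to the right side, so the middle term does too. Any $\varphi\in C_c^\infty(\Omega)$ is a difference of two smooth psh functions on $\mathbb C^n$. Hence
$$\int\varphi\circ\gamma^*\,d\lambda=\lim_j\int\varphi\circ\gamma_{G_j}^*\,d\lambda=0 .$$
Thus $\gamma^*\in\partial\Omega$ almost everywhere. ∎

## 7. Proof of Theorem C

We use a ramification scheme like those of Wermer and Dujardin [Du]. Let $\mathbb B\subset\mathbb C^2$ be the unit ball.

Let $K\subset[-1,0]$ be a Cantor set whose nonempty relatively open subsets have positive length. Let $\phi''=\mathbf 1_K$, with $\phi=0$ on $(-\infty,-1]$. Then $\phi(\log|\xi|)$ is subharmonic and $C^{1,1}$, and its Laplacian has compact, nowhere dense support. Composing with an affine map, we obtain for each $\delta>0$ a subharmonic $C^{1,1}$ function $v_\delta$ such that $K_\delta=\operatorname{supp}\Delta v_\delta$ is nowhere dense and $0\in K_\delta\subset\delta\mathbb D$.

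To a pair $(P,\delta)$, with $P$ a nonconstant polynomial, associate the sets
$$S=\mathbb B\cap P^{-1}(K_\delta)\ \subset\ N=\mathbb B\cap\{|P|<\delta\}.$$
The set $S$ is nowhere dense. We build a tree of pairs with root $(w^2-z^3,1)$.

Given $(P,\delta)$, choose points $q_l\in N\setminus S$ that accumulate at every point of $S$. We require that $dP(q_l)\ne0$, that the values $\sigma_l=P(q_l)$ are distinct, and that $\operatorname{dist}(\sigma_l,K_\delta)\to0$. Choose disjoint discs $D_l\subset\delta\mathbb D\setminus K_\delta$ centred at the $\sigma_l$. Choose affine functions $\ell_l$ with $\ell_l(q_l)=0$ and $d\ell_l\wedge dP\neq0$ at $q_l$. The children of $(P,\delta)$ are the pairs $(P_l,\delta_l)$, where
$$P_l=(P-\sigma_l)^2-\eta_l\,\ell_l^3$$
and $\eta_l,\delta_l>0$ are so small that $N_l\subset P^{-1}(D_l)$. The sets $N_l$ are disjoint and lie in $N\setminus S$. The curve $\{P_l=0\}$ has an ordinary cusp at $q_l\in S_l$.

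Enumerate all the pairs as $(P_j,\delta_j)$, with cusps $q_j$. The sets $S_j$ are pairwise disjoint, and the cusps are dense in their union. Put
$$u=\sum_j\varepsilon_j\,v_{\delta_j}\circ P_j,$$
with $\varepsilon_j>0$ so small that the series converges in $C^{1,1}(\overline{\mathbb B})$. At almost every point at most one summand has a nonzero Levi form, and that form has rank one. So $(dd^cu)^2=0$. The support of $dd^cu$ is the closure of $\bigcup S_j$ in $\mathbb B$.

Let $\gamma$ be a harmonic disc with centre $q_j$. Each summand is subharmonic along $\gamma$, so each is harmonic along $\gamma$. Since $0\in K_{\delta_j}$, the open mapping theorem forces $P_j\circ\gamma\equiv0$. As $q_j$ is a cusp, $\gamma'(0)=0$.

Let $X_i$ be the set of centres of harmonic discs with $|\gamma|\le1-1/i$ and $|\gamma'(0)|\ge1/i$. By Montel's theorem $X_i$ is compact. It contains none of the cusps, so it meets $\operatorname{supp}dd^cu$ in a relatively nowhere dense set. Every point of an embedded harmonic disc lies in some $X_i$. ∎
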